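\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\torz}[1]{\Z/#1\Z}
\newcommand{\dm}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Torsion of elliptic curves over septic fields]{Classification of torsion of elliptic curves\\ over septic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all groups that occur as the torsion group of an elliptic curve over a number field of degree $7$. They are the $38$ groups known to occur infinitely often, together with $\torz{25}$, $\torz{33}$ and $\torz{36}$. The proof needs no new machine computation. It uses reduction at primes dividing the level, and a criterion for a divisor to be principal that rests on the unbounded denominators theorem.
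\end{abstract}
\maketitle

\section{Introduction}

Let $\Phi(d)$ be the set of groups $E(K)_\tors$, where $K$ is a number field of degree $d$ and $E/K$ is an elliptic curve. Merel \cite{merel} proved that it is finite. It is known for $d=1$ by Mazur \cite{mazur}, for $d=2$ by Kenku, Momose and Kamienny \cite{KeM,kamienny}, for $d=3$ by Derickx, Etropolski, van Hoeij, Morrow and Zureick-Brown \cite{DEHMZ}, for $d=4$ by Derickx and Najman \cite{DN}, and for $d=5,6$ by Najman \cite{N5,N6}. We treat $d=7$.

Let $\Phi^\infty(d)$ consist of the groups that occur for infinitely many $j$-invariants, and call the other members of $\Phi(d)$ \emph{sporadic}. There are three sporadic groups in degree $5$ and four in degree $6$. By Derickx--van Hoeij \cite{DvH} and Najman--Varivoda \cite{NV},
\begin{equation}\label{eq:inf}
\Phi^\infty(7)=\{\torz n: n\le 30,\ n\ne25,29\}\cup\{\torz2\times\torz{2n}:n\le10\}.
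\end{equation}

\begin{theorem}\label{thm:main}
The torsion groups of elliptic curves over number fields of degree $7$ are exactly the following $41$ groups:
\begin{alignat*}{2}
&\torz n,\qquad&&n=1,\dots,28,\ 30,\ 33,\ 36,\\
&\torz2\times\torz{2n},\qquad&&n=1,\dots,10.
\end{alignat*}
Thus the sporadic groups in degree $7$ are $\torz{25}$, $\torz{33}$ and $\torz{36}$.
\end{theorem}

Van Hoeij \cite{vH} found points of degree $7$ on $X_1(25)$, $X_1(33)$ and $X_1(36)$. Our task is to show that nothing else occurs. In contrast with degrees $5$ and $6$, every sporadic group turns out to be cyclic.

\begin{corollary}\label{cor:points}
The curve $X_1(n)$ has a non-cuspidal point of degree $7$ exactly when $n\le28$ or $n\in\{30,33,36\}$, and $X_1(2,2n)$ has one exactly when $n\le10$.
\end{corollary}

In \cite{N6} Najman reports having AI-generated arguments, still to be verified, for the degrees $7$ to $10$. Those arguments were not available to us.

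\subsection*{Outline of the proof and of the paper}
There are $58$ groups to exclude (Section \ref{sec:groups}). As in \cite{DN,N5}, we turn a point of degree $7$ into a function that cannot exist. In those papers and in \cite{N6}, the small levels are settled by computer at primes of good reduction. We mostly reduce at a prime dividing the level. There an involution, or an operator built from $U_p$, yields a function of small degree, and the supersingular points and cusps force it to have too many zeros.

To produce these functions we must know that a torsion class with trivial reduction is zero, even at $2$. This is Proposition \ref{prop:key}, which we deduce from the theorem of Calegari, Dimitrov and Tang \cite{CDT}. It is related to the results of Mazur \cite{mazur} and Vatsal \cite{vatsal} on subgroups of multiplicative type; see also \cite{RT} for recent work on the rational torsion of modular Jacobians. Sections \ref{sec:odd} and \ref{sec:oddp} treat odd levels, Section \ref{sec:even} even cyclic groups, and Section \ref{sec:noncyclic} non-cyclic groups. Several results that we cite were obtained by computer. The calculations in this paper can be done by hand.

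\section{Notation and auxiliary results}\label{sec:prelim}

We write $(m,n)$ for $A=\torz m\times\torz n$, and $X=X_1(m,n)$ for the modular curve of triples $(E,Q,P)$ with $Q,P$ independent of orders $m,n$. Its Jacobian is $J$, and $i(X)$ is the degree of $j$ on $X$. Apart from one use of $X_1(3,21)$, always $m\le2$. Let $c_1$ be the cusp given by the Tate curve with $P=q^{1/n}$, $Q=\zeta_m$. The \emph{$\mu$-cusps} of $X_1(n)$ are the $\varphi(n)/2$ conjugate cusps, defined over $\Q(\zeta_n)^+$, at which $P$ is a root of unity.

Diamond operators are written $\dm a$. For odd $n$ put $A_2=T_2-1-2\dm2$. For a given prime $p\mid n$ put $U(E,P)=\sum_B(E/B,P)$, where $B$ runs over the $p$ subgroups of order $p$ not contained in $\dm P$. We use the following known results, as well as the Manin--Drinfeld theorem.

\begin{itemize}
\item $J_1(n)(\Q)$ is finite for $n\le55$, $n\ne37,43,53$, and for $n=66,69,75,81$ \cite[Theorem 3.1]{DEHMZ}. So are $J_1(2,n)(\Q)$ for $n\le36$ and $J_1(3,21)(\Q(\zeta_3))$ \cite[Theorem 4.1]{DS}.
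\item Let $n\in\{57,63,65,125\}$, or let $n\ge77$ be a product of two primes between $5$ and $19$. Then $(\dm a-1)J_1(n)(\Q)$ is finite for some $\dm a\ne1$ of order prime to $7$. Any $a$ works for $n=57,65$, and $a=5$ works for $n=63$ \cite[Tables 2 and 4]{N5}.
\item For $n=23,33,34,35,38,39$ the $\Q$-gonality of $X_1(n)$ is $7,10,10,12,12,14$ \cite{DvH}. It is at least $8$ for $n=42,46,50$ and for $X_1(2,n)$ with $n=22,24,26,28,30,36$ \cite[Table 1]{NV}. Also $\gon_{\mathbb C}X\ge 325\,i(X)/2^{15}$ (\cite{abramovich}; see \cite[\S2]{N5}).
\item Over a septic field, torsion primes are at most $23$ \cite{DKSS}, and a CM curve has at most $6$ torsion points \cite[\S4.7]{CCRS}.
\item For prime $n$, let $c_k$ be the rational cusp with $P=t^k$, $q=t^n$. The modular units supported on these cusps are constant multiples of products of the Klein forms $\vartheta_a$, of weight $-1$. At $c_k$, with $j=ak\bmod n$, one has $\vartheta_a=\pm t^{-j(n-j)/2n}\prod_{0<\nu\equiv\pm j}(1-t^\nu)$ \cite{KL}.
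\end{itemize}

\subsection*{Reduction modulo $p$}
Fix a prime $p$. Normalize $v(p)=1$, put $\pi=1-\zeta_p$, and write $n=p^kM$ with $p\nmid M$. Our model of $X$ is the normalization of the $j$-line over $\Z_p$, or over a finite extension when convenient. For (R1) and (R2) see \cite[Chapters 10--13]{KM} and \cite{katz}.

\smallskip
(R1) At an ordinary point or a cusp, a subgroup $A^0\subseteq A$ falls into $\mu_{p^\infty}$. The components of the special fibre over $\Z_p$ correspond to the possible $A^0$. They are Igusa curves, they meet only at supersingular points, and each passes once through every such point. The supersingular points correspond to those of the curve $X'$ given by the prime-to-$p$ level structure, and there are at least $(p-1)i(X')/12$ of them. We say that a point of $X$ is \emph{on} a component if it reduces to a non-supersingular point of it.

\smallskip
(R2) Every non-supersingular residue disc has a coordinate $t$ that is a root of the Tate or Serre--Tate parameter $q$. It reduces to $0$ at a cusp and to $1$ otherwise. Torsion and isogenies of $p$-power order are computed as on $\mathbb G_m/q^\Z$. For $p=2$, the forms $dt/t$ glue to a differential on each component. Away from the supersingular points it has simple poles at the cusps and no other zeros or poles.

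\smallskip
(R3) Consider a point over a $p$-adic field with ramification index $e$ and residue degree $f$. Suppose it is on the component with $\#A^0=p^a$. If $\#(A/A^0)>2$, then $E$ is semistable, so $\varphi(p^a)\mid e$, and $\#(A/A^0)$ divides $\#\bar E(\F_{p^f})$ unless the reduction is a cusp. In any case $\varphi(p^a)\mid 2e$.

Suppose instead that the point is supersingular and $M\ge5$. Then $E$ has good reduction, $M\mid\#\bar E(\F_{p^f})$ and $e\ge p^k$; also $e\ge3$ if $p=m=2$. Indeed, let $z$ be a parameter of the formal group. Then $p$ is a unit times $\prod_{0\ne T\in E[p]}z(T)$, and $\ord z(pR)>p\ord z(R)$ for $p$-power torsion points with $pR\ne0$.

For $f=1,\dots,7$ we have $\#\bar E(\F_{2^f})\le5,9,14,25,44,81,151$, and this number is even exactly when $\bar E$ is ordinary.

\smallskip
(R4) For a function $g$ and a component $Y$, let $v_Y(g)$ be the valuation of $g$ along $Y$, and $\deg_Yg$ the number of zeros minus poles on $Y$. Then $-\deg_Yg$ is the total order at the supersingular points of the reduction of $g$ on $Y$, after scaling. For functions whose divisors avoid the supersingular points, $\sum_Yv_Y(g)\deg_Yh$ is symmetric in $g$ and $h$, being minus the intersection number of their vertical divisors. If moreover all $\deg_Yg$ vanish, then $v_Y(g)$ is independent of $Y$.

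\smallskip
If a $\Q_p$-rational divisor reduces to cusps, its \emph{shadow} is obtained by replacing each geometric point by the cusp in whose disc it lies. The shadow is $\Q_p$-rational. So it is $\Q$-rational if the fields of the cusps involved have only one prime above $p$.

The next lemma is Ogg's argument \cite{ogg}.

\begin{lemma}\label{lem:ogg}
Let $X$ be a quotient of $X_1(n)$, $n$ odd, by diamond operators. Its gonality over $\F_4$, and hence over $\Q_2(\zeta_3)$, is at least $i(X)/60$.
\end{lemma}

\begin{proof}
The square of Frobenius on $y^2+y=x^3$ is $-2$, so it acts on the supersingular points of $X$ as $\dm2$. For a function $g$ of degree $d>0$ over $\F_4$, the distinct maps $g^4$ and $g\circ\dm2$ therefore agree at $i(X)/12$ or more points. They can agree at no more than $5d$ points.
\end{proof}

\begin{lemma}\label{lem:values}
Let $J_1(n)(\Q)$ be finite. Let $T=A_2$, or $T=(1-\dm a)(U-1)$ with $a\equiv1\bmod n/p$ and $n\ne p$. Let $D$ be a rational non-cuspidal divisor with $TD=\ddiv F$, $F\in\Q(X)$. Consider the cusps $c$ such that $T^tc=0$ and no term of the transpose $T^t$ sends $c$ to $c_1$. The values of $F$ at these cusps differ by roots of unity. In particular $F(c)^2\in\Q$ at the $\mu$-cusps.
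\end{lemma}

\begin{proof}
The Tate curve shows that $Tc_1=0$ and that $T^t$ kills the $\mu$-cusps. Choose $g$ with $\ddiv g=e(D-(\deg D)c_1)$, $e>0$. Then $F^e$ is a constant multiple of $g\circ T^t$, which equals $1$ at the cusps in question. The last claim holds because the $\mu$-cusps are conjugate and real.
\end{proof}

\section{The groups that have to be considered}\label{sec:groups}

The list in Theorem \ref{thm:main} is closed under taking subgroups. Over a septic field, $m\le2$ by the Weil pairing, and all torsion primes are at most $23$. So a torsion group outside the list contains one of the $58$ minimal groups in Table \ref{tab:groups}.

\begin{table}[ht]
\centering
\begin{tabular}{ll}
\toprule
groups ($\ell,\ell'$ denote primes)&treated in\\
\midrule
$\torz n$, $n=45,51,69,75,81,99,125$&Proposition \ref{prop:odd}\\
$\torz{\ell\ell'}$, $5\le\ell\le\ell'\le19$, $\ell\ell'\ge49$&Proposition \ref{prop:odd}\\
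$\torz{23\ell}$, $5\le\ell\le23$&Proposition \ref{prop:23}\\
$\torz n$, $n=35,39,57,63$&Propositions \ref{prop:35}, \ref{prop:63}\\
$\torz n$, $n=34,38,42,46,50,54,66$&Proposition \ref{prop:2M}\\
$\torz n$, $n=32,40$&Proposition \ref{prop:32}\\
$(2,n)$, $n=22,24,26,28,30,36$&Propositions \ref{prop:22}--\ref{prop:24}\\
$\torz n$, $n=44,48,52,56,60,72$&see below\\
\bottomrule
\end{tabular}
\medskip
\caption{The groups to be excluded.}\label{tab:groups}
\end{table}

The last row follows from the one before it: if $P$ has order $4k$, then $E/\dm{2kP}$ has a rational subgroup $(2,2k)$.

By Mazur's theorem, a curve over a septic field containing one of these groups gives a non-cuspidal closed point of degree $7$ on $X$. \emph{In each proof below, $D$ is such a point, and we derive a contradiction.} Since $D$ is not CM, the automorphisms of the level structure act freely, modulo $\pm1$, on its orbit. So no non-trivial one of order prime to $7$ preserves $D$.

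\section{Divisors congruent to zero}\label{sec:key}

Let $v(\varpi)>0$. For a divisor $Z$, we write $Z\equiv0\bmod\varpi$ if at every point $y$ of the special fibre $Z$ has a formal local equation $f_y$ with $f_y\equiv1\bmod\varpi$ at the generic point of each branch. At supersingular points, $f_y$ may be taken on the universal deformation space. For example, a $\Q_p$-rational divisor in the smooth locus whose reduction is zero is $\equiv0\bmod p$.

\begin{proposition}\label{prop:key}
Let $Z\equiv0\bmod\varpi$ be a divisor on $X_1(m,n)$ with torsion class, where $p=3$ if $m=3$. Then $Z$ is principal in each of the following cases:
\begin{enumerate}
\item $v(\varpi)>v(\pi)$;
\item $Z$ is defined over $\Q(\zeta_p)$ and $\varpi=\pi$;
\item $p=2$, $\varpi=\sqrt2$, and $Z$ is defined over $\Q$ and avoids the supersingular points.
\end{enumerate}
If $Z=\ddiv F$, then $F$ can be scaled so that $G=(F-1)/\varpi$ reduces to a rational function on the special fibre with the same polar parts as the $(f_y-1)/\varpi$.
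\end{proposition}

\begin{proof}
We begin with the last claim. Extend scalars so that the fibre is reduced, and scale $F$ so that $\min_Yv_Y(F)=0$. By normality each $w_y=F/f_y$ is regular. On a component with $v_Y(F)=0$ the reduction of $F$ is thus everywhere regular, hence a non-zero constant. So $w_y$ is a unit at the supersingular points, and therefore everywhere. Rescale so that $w_{c_1}(c_1)=1$. If $\rho=\min_Yv_Y(F-1)$ were less than $v(\varpi)$, then $(F-1)/p^\rho\equiv(w_y-1)/p^\rho$ would reduce to a non-zero regular function on the connected fibre vanishing at $c_1$. Hence $w_y\equiv1\bmod\varpi$ for all $y$, which is the claim.

Now suppose that $Z$ is not principal. Passing to a multiple, assume that its order is a prime $\ell$. Write $\ell Z=\ddiv u$ and apply the above to $u$, with $w_y=u/f_y^\ell$. If $\ell\ne p$, or in case (1), the binomial series gives canonical $\ell$-th roots of the $w_y$, and of $u$ away from the reduction of $Z$. They glue to an $\ell$-th root of $u$, a contradiction.

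So let $\ell=p$, in case (2) or (3). Let $Y$ be the component through $c_1$. It has multiplicity one, so we may take $f_y\equiv1\bmod\pi$ along $Y$, with $f_{c_1}$ defined over $\Q_p(\zeta_p)$. Then $f_y^p\equiv1$ modulo $p$ on all components, and modulo $p\pi$ on $Y$. Hence $(u-1)/p$ reduces on $Y$ to a regular function vanishing at $c_1$, that is, to $0$. Thus $w_{c_1}\in1+p\pi t\,\Z_p[\zeta_p][[t]]$, and its $p$-th root has integral coefficients.

The function $u^{1/p}$ defines a connected \'etale cover of $X$ of degree $p$, corresponding to a subgroup $\Gamma'$ of the group $\Gamma=\pm(\Gamma_1(n)\cap\Gamma(m))$. Choose $g\in\Q(\zeta_p)(X)^\times$ such that $h=gu^{1/p}$ has poles only above $c_1$, and normalize the leading coefficient of $h$ at $c_1$ to be $1$. We have just seen that the coefficients of $h$ are bounded at $p$.

At any other prime, the congruence modular function $h^p$ has bounded coefficients, and its zeros have multiplicities divisible by $p$. By Weierstrass preparation it is a constant times $W^p$ times a power of $t^p$ times an integral series $1+O(t)$. Here $W$ is a polynomial, equal to $1$ at almost all primes. So $h$ has bounded denominators.

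By \cite[Theorem 1]{CDT}, a modular form for a subgroup of finite index with coefficients in $\Z$ is a congruence form. Multiply $h$ by a power of $\Delta$, and apply this to its coordinates in a basis of $\Z[\zeta_p]$, which are linear combinations of its conjugates. We find that $\Gamma'$ is a congruence subgroup. It contains all parabolic elements of $\Gamma$, so it contains $\Gamma(n)$ by Wohlfahrt's theorem \cite{wohlfahrt}. These elements and $-1$ generate $\Gamma$, a contradiction.
\end{proof}

In particular, for odd $n$, reduction modulo $2$ is injective on $J_1(n)(\Q)_\tors$. For $p=2$ and any field of definition, (1) gives $2Z\sim0$ if $\varpi=2$, and $4Z\sim0$ if $\varpi=\sqrt2$. When $Z$ is rational we take $F\in\Q(X)$.

\begin{lemma}\label{lem:cusp}
Let $X=X_1(n)$ with $n=34,38,42,46,50,54,66$, or $X=X_1(2,n)$ with $n=22,26,28,30,36$. Then $D$ modulo $2$ contains no supersingular point, and is not supported on cusps.
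\end{lemma}

\begin{proof}
By (R3), a supersingular point needs local degree at least $8$. Suppose $D$ reduces to cusps, with shadow $C$. If $C$ is rational, then $D\sim C$ by Proposition \ref{prop:key}, but the gonality exceeds $7$. The shadow can fail to be rational only on $X_1(66)$, $X_1(34)$, $X_1(42)$ and $X_1(2,28)$.

On $X_1(66)$ we have $2D\sim2C$, while $\gon_{\mathbb C}X>14$. On the other three curves $C$ is defined over $\Q(\sqrt{17})$ or $\Q(\sqrt{-7})$; let $C'$ be its conjugate. On $X_1(34)$ the relation $2(C-C')\sim0$ gives a rational class of degree $8$ that moves, although the gonality is $10$.

On the last two curves the positive part of $C-C'$ has degree $3$ or $6$. In the second case $D$ lies in the smooth locus. So $4(C-C')$ or $2(C-C')$, respectively, is the divisor of a function $u$ of degree $12$ over $\Q(\sqrt{-7})$. It is invariant under the diamond operator of order $3$, and has degree $4$ on the quotient. Modulo $7$ its divisor is on the component with $\#A^0=7$. By (R4), $u$ reduces to a constant on the other component. So it takes the same value at the six supersingular points, which is impossible in degree $4$.
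\end{proof}

\begin{lemma}\label{lem:inv}
Let $p=2$, and let $\tau$ be an involution acting as $t\mapsto-t$ on a component $Y$. Suppose $\ddiv F=(1-\tau)B$ and $F\equiv1\bmod2$ along $Y$. After scaling, $F\circ\tau=1/F$, so $F=\pm1$ at the cusps fixed by $\tau$. The reduction $k$ of $(F-1)/2$ on $Y$ satisfies
\begin{equation}\label{eq:k}
dk=(k^2+k)\,dt/t .
\end{equation}
Its poles outside the supersingular points are simple, and are the non-cuspidal points of odd multiplicity in the reduction of $B$. If $k$ is not constant, then $k^2+k$ has a zero of odd order at every cusp of $Y$, and its other zeros have even order.
\end{lemma}

\begin{proof}
The constant $F\cdot(F\circ\tau)$ equals $F(c)^2$ for a cusp $c$ on $Y$, and we divide by $F(c)\equiv1\bmod 2$. Expanding $F(t)F(-t)=1$ modulo $8$ gives \eqref{eq:k}. The poles are read off from the local equations $\prod((t-t_i)/(t+t_i))^{\pm1}$. The last claim follows by taking residues in $d\log(k/(k+1))=dt/t$.
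\end{proof}

\section{Odd levels and reduction modulo $2$}\label{sec:odd}

Let $n\ge45$ be an odd level from Table \ref{tab:groups}. An ordinary non-cuspidal point of $X_1(n)_{\F_2}$ of degree at most $7$ has degree $7$ and requires $107\le2n\le151$. The supersingular group orders in this range are $49,57,65,73,81,113,129,145$, and the groups of order $49$ and $81$ are not cyclic. Hence $D$ reduces to cusps unless $55\le n\le75$.

\begin{proposition}\label{prop:odd}
The groups in the first two rows of Table \ref{tab:groups} do not occur over septic fields.
\end{proposition}

\begin{proof}
Let $C$ be the shadow of $D$ when $D$ reduces to cusps. For $n=45,49,51,81$ we get $2D\sim2C$, but the gonality exceeds $14$ by Lemma \ref{lem:ogg}. For $n=99$, the $11$-part of $P$ is not a root of unity at any cusp of $C$, for reasons of degree. So the image of $C$ on $X_1(33)$ is rational and equivalent to the image of $D$, although the gonality is $10$. For the other $n\ge77$, the non-zero divisor $2(\dm a-1)(D-C)$ is principal. It gives a function of degree at most $28$, whereas $i(X)/60\ge48$.

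By the Eichler--Shimura relation, $A_2D\equiv0\bmod2$. Also $A_2D\ne0$, since a $2$-power isogeny class is infinite. For $n=55,69,75$ we get a function of degree at most $21$, whereas $i(X)/60\ge24$.

Let $n=65$, so that $i(X)=2016$. Cuspidal reduction is excluded as for $n\ge77$. If the reduction $\bar D$ is a supersingular point of degree $6$ plus a rational cusp $c$, then $(\dm2-1)(D-c)\equiv0\bmod2$, and we get a function of degree $8$.

Otherwise $\bar D$ is an ordinary point of degree $7$. Write $(\dm2-1)A_2D=\ddiv F$. Then $G=(F-1)/2$ has poles bounded by $\bar D+2\dm2\bar D+2\dm4\bar D$. At $\dm4\bar D$ the local equation has the form
\begin{equation}\label{eq:ver}
\frac{t^2-t_0}{(t-t_1)^2}\equiv1+2\Bigl(\frac{\ast}{(t-1)^2}+\frac1{t-1}\Bigr)\bmod4,\qquad t_0\equiv t_1\equiv1\bmod2,
\end{equation}
so $G$ is not constant. The function $G^4-G\circ\dm2$ has at most $7(1+4+8+8)=147$ poles, yet it vanishes at $168$ supersingular points.
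\end{proof}

The next proof uses no information on the rank of $J_1(23\ell)$.

\begin{proposition}\label{prop:23}
For primes $5\le\ell\le23$, the group $\torz{23\ell}$ does not occur over septic fields.
\end{proposition}

\begin{proof}
Let $D_1,D_2$ be the points of degree $7$ on $X_1(23)$ given by $x_1=(E,\ell P)$ and $x_2=(E/\dm{23P},P)$. At a potentially multiplicative place, let $q_1,q_2$ be their Tate parameters. Call the place of the \emph{first kind} if $q_1=q_2^\ell$, and of the \emph{second kind} if $q_2=q_1^\ell$. If $x_1$ reduces to a rational cusp, so does $x_2$. If $x_2$ reduces to the rational cusp $c$, then $x_1$ reduces to $c$ at a place of the first kind. At a place of the second kind it reduces to $\dm\ell c$, or to a $\mu$-cusp if $\ell=23$.

\emph{A pencil.} At $2$ both $D_i$ reduce to rational cusps, so they are equivalent to their shadows $C_i$. All closed points of $X_1(23)_{\F_2}$ of degree at most $6$ are rational cusps. Hence, modulo $2$, the member of the pencil $|C_i|$ through a rational cusp outside $C_i$ consists of rational cusps. This equivalence lifts to $\Q$. So $C_i$ is the zero divisor of a product $u_i$ of Klein forms, and $D_i$ is a fibre of $u_i$.

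It follows that at all places above $2$ we have $v(q_i)=\nu_i/m_i$, where $\nu_i$ is fixed and $m_i\le7$ is the multiplicity of the relevant cusp in $C_i$. A place of the second kind has $\zeta_\ell$ in its residue field, so $m_i\ge3$ there. If both kinds occurred, comparing $v(q_1)/v(q_2)$ would give $\ell^2\le49/3$. The second kind cannot occur alone, as the order of $2$ modulo $\ell$ does not divide $7$. Thus all places above $2$ are of the first kind, and we may take $u_1=u_2=u$. Put $r_i=u(x_i)\in\Q^\times$.

\emph{We claim that $r_1=\pm r_2^\ell$.} By (R4) at $23$, the function $u$ is a unit away from the cusps on the whole integral model. Suppose $r_1$ or $r_2$ is not a unit at an odd prime. Then both $D_i$ reduce to cusps there (to rational cusps, if the prime is $23$). By Proposition \ref{prop:key}(1) their shadows are fibres of $u$.

A cuspidal fibre containing a $\mu$-cusp $c$ has $11$ distinct conjugates, so it would equal $7c$. This contradicts the Riemann--Hurwitz formula in genus $12$. So there are no places of the second kind if $\ell=23$. If $\ell\ne23$, the two shadows differ by $(\dm\ell-1)B$, where $B$ comes from the places of the second kind. If $B\ne0$, then $\deg B=7$ by the gonality, and $\dm\ell$ preserves the pencil. Having order $11$, it then preserves each fibre, which is absurd. So all places are of the first kind, $v(r_1)=\ell v(r_2)$, and the claim follows.

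\emph{Conclusion.} Some rational cusp $c$ has $u(c)=\pm1$. Otherwise $u$ or $1/u$ has at least six distinct poles, with leading coefficients $\pm1$. Its trace to $X_0(23)$ then has a single pole, at a cusp, of order exactly $1$ or $2$. But $X_0(23)$ has genus $2$ and its cusps are not Weierstrass points.

As $r_2\ne\pm1$, Zsigmondy's theorem gives a prime modulo which $r_1\equiv u(c)$ and $r_2\not\equiv0,\infty,\pm1$. At some place above it, $x_1$ reduces to $c$. Then $x_2$ reduces to a rational cusp, where $u$ is $0$, $\infty$ or $\pm1$. This is a contradiction.
\end{proof}

\section{Reduction at an odd prime dividing the level}\label{sec:oddp}

\begin{proposition}\label{prop:35}
The groups $\torz{35}$, $\torz{39}$ and $\torz{57}$ do not occur over septic fields.
\end{proposition}

\begin{proof}
Write $n=pM$ with $(p,M)=(5,7),(3,13),(3,19)$. There are $s=8,14,30$ supersingular points, and two components: $Y_0$ with $A^0=0$, and $Y_1$. Over $\Z_p[\zeta_p]$ both are cyclic covers of $X_1(M)$ of degree $p-1$. Their group is generated by the diamond operator $\delta$ that doubles the $p$-part of $P$. Inertia acts on $Y_1$ through this group. So the reduction of $D$ on $Y_1$ is $\delta$-invariant; let $(p-1)b$ be its degree.

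\emph{Two special cases for $n=39$.} By (R3), supersingular reduction occurs only for $n=39$, with local degree $6$ and $\#\bar E(\F_9)=13$. Such a point is fixed by $\beta=\dm{16}$. As $\beta$ has order $3$, for a local equation $f$ of $D$ the function $\beta f/f$ takes the value $1$ at this point on both branches. The branches cross transversally, so after division by a unit it is $\equiv1\bmod\pi$. The operator $\beta$ also preserves each cuspidal closed point of degree $3$ on $Y_0$.

So suppose that $D$ has a supersingular point, or reduces to cusps including one of these cubic cusps. Let $C$ be the shadow of the rest of $D$, which is rational. Then $(1-\beta)(D-C)\equiv0\bmod\pi$ gives a function of degree at most $11<14$. We may exclude these cases.

\emph{Invariant reduction.} Let $D'$ be the non-cuspidal part of the reduction on $Y_0$, of degree $d'$, and let $C$ be the shadow of the other points on $Y_0$. For $p=3$, (R3) shows that $D'$ is zero or a single point of degree at least $4$, and of degree at least $6$ if it is $\delta$-invariant.

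Suppose $\delta D'=D'$. Then $C$ is rational, and $(1-\delta)(D-C)\equiv0\bmod\pi$ gives a function of degree at most $7+\deg C$. For $n=57$ this contradicts Lemma \ref{lem:ogg}. For $n=35,39$, either $\deg C=7$ and $D\sim C$, or $\deg C\le3,6$ respectively. Both contradict the gonality.

\emph{The main case.} Let $\delta D'\ne D'$, and put $Z=(1-\delta)(U-1)D$. By (R2), $U$ sends the point $t$ on $Y_0$ to the point $t^p$ above its Frobenius image, and to $p-1$ points $\zeta t$ on $Y_1$, one on each sheet. It sends the point $t$ on $Y_1$ to the $p$ points $t^{1/p}$ on $Y_1$. Thus $Z\equiv0$ modulo $p$ on $Y_0$ and modulo $\pi$ on $Y_1$, and $Z=\ddiv F$. There are three kinds of contributions to the local equations on $Y_1$.
\begin{itemize}
\item Points near cusps of $Y_0$ contribute $1$ modulo $p$.
\item Points on $Y_1$ contribute, to $(F-1)/\pi$, poles of total order at most $(p+1)b$ on each sheet.
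\item Suppose $D'$ has multiplicity $m_j$ on the sheet $j\in\F_p^\times$ above a geometric point of $X_1(M)$. Its contribution is $\prod_j\bigl((t-\zeta^{1/j})/(t-\zeta^{2/j})\bigr)^{m_j}$ modulo $p$. Put $\sigma_r=\sum m_jj^{-r}$. If $\sigma_1\ne0$, the coefficient of $\pi$ has a simple pole. If $p=5$ and $\sigma_1=0\ne\sigma_2$, that coefficient vanishes and the coefficient of $\pi^2$ has a double pole.
\end{itemize}
Suppose $Z\equiv0\bmod\pi^r$ with $r<p-1$, and let $G$ be the reduction of $(F-1)/\pi^r$ on $Y_1$. At a supersingular point the model over $\Z_p$ is $xy^{p-1}=p$, and $xy^r$ divides $F-1$. Since $x^{1/(p-1)}$ is a parameter on the Igusa curve $Y_1$, the function $G$ vanishes there to order at least $p-1-r$. For $n=35,39$ it also vanishes at the twelve $\mu$-cusps if $Z$ avoids their discs. Indeed, Lemma \ref{lem:values} then gives $F(c)\in1+p\Z_p$.

Let $p=3$ and $r=1$. Then $G$ is non-constant of degree at most $2d'+8b\le18$. This is less than $s$ unless $n=39$ and either $d'=7$ or $b=1$. In those cases $Z$ avoids the discs of the $\mu$-cusps, and $G$ would have $26$ zeros.

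Let $p=5$. As $d'\ge2$, the divisor $Z$ avoids the discs of the $\mu$-cusps. So $G$ has at least $36$ zeros if $r=1$, and $28$ if $r=2$. A non-cuspidal point of $X_1(7)(\F_5)$ has trace of Frobenius $-1$, so $m_j=m_{-j}$ above it. There $\sigma_1=0$, and $\sigma_2=0$ only if all $m_j$ are equal. Above any other point $\sum m_j\le3$, and then $\sigma_1=\sigma_2=0$ forces all $m_j=0$.

Suppose $b=0$. If some $\sigma_1\ne0$, take $r=1$; then $0<\deg G\le28$. Otherwise take $r=2$; then $d'\le6$ and $0<\deg G\le24$. Both are impossible. So $b=1$. If $d'=2$, then $(1-\delta^2)(D-C)$ gives a function of degree $8$.

It remains to treat $d'=3$, $r=1$. Here $G$ has exactly the $36$ zeros listed above. Its poles lie above a cubic point, a rational point $y$, and, with order $5$, a rational point $y'=\dm5y\ne y$ of $X_1(7)$. The local equation above $y'$ is $(t^5-t_0)/(t^5-t_1)$, so the polar part there is a fifth power.

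Use the Tate normal form with parameters $d^3-d^2$ and $d^2-d$. Modulo $5$ the supersingular points and the $\mu$-cusps are the zeros of
\[
H=(d^2-d+1)(d^6-d^5+1)\quad\text{and}\quad \kappa=d^3+2d^2+1 .
\]
Up to diamond operators, $y'$ is $0$ or $-1$. Put $e=d-y'$. Then $G^4$ is a constant times $H^3\kappa^4/(B^4e^{20})$, where $\deg B\le4$ and $B$ has an irreducible cubic factor. The condition on the polar part says that $B$ is proportional to $H^2\kappa$ modulo $e^5$. But modulo $e^5$,
\[
H^2\kappa\equiv1-2e\quad(y'=0),\qquad H^2\kappa\equiv-(e-3)^2(e^2+2)\quad(y'=-1),
\]
and neither polynomial has an irreducible cubic factor.
\end{proof}

\begin{proposition}\label{prop:63}
The group $\torz{63}$ does not occur over septic fields.
\end{proposition}

\begin{proof}
Take $p=3$. By (R3), either $D$ reduces to cusps, or it has one non-cuspidal place. That place has $A^0=0$ and degree at least $5$, or $\#A^0=3$ and degree $6$.

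In the last case $\dm{22}$ acts on the component by $t\mapsto\zeta_3t$. Let $c$ be the shadow of the remaining point. Then $(\dm5-1)(\dm{22}-1)(D-c)$ is non-zero and principal. This gives a function of degree at most $16$, contradicting Lemma \ref{lem:ogg}.

Otherwise let $D^*$ be the image of $D$ on $X_1(63)/\dm{22}$. Over $\Q(\zeta_3)$ this curve is identified with $X_1(3,21)$ through $E\mapsto E/\dm{21P}$. Its special fibre is reduced, and its gonality is at least $576/60>9$. All shadows are defined over $\Q(\zeta_3)$, so $D^*$ cannot reduce to cusps. Hence at least five of its points are on the component $A^0=\dm Q$. There $\tau\colon P\mapsto P+Q$ acts by $t\mapsto\zeta_3t$. If $C$ is the shadow of the other points, then $(1-\tau)(D^*-C)$ gives a non-constant function of degree at most $9$.
\end{proof}

\section{Cyclic groups of even order}\label{sec:even}

From now on $p=2$. We write $D'$ for the non-cuspidal point of the reduction of $D$ under discussion, and $d'$ for its degree.

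\begin{proposition}\label{prop:2M}
The groups $\torz{2M}$, $M=17,19,21,23,25,27,33$, do not occur over septic fields.
\end{proposition}

\begin{proof}
The components $Y_0$ (with $A^0=0$) and $Y_1$ are copies of $X_1(M)_{\F_2}$, exchanged by the Atkin--Lehner automorphism at $2$. By Lemma \ref{lem:cusp} and (R3) we may assume that $D'$ lies on $Y_1$, and $d'\ge5$. The rest of $D$ has a rational shadow $C$, with degree $b_i$ on $Y_i$. Put $Z=(U-2\dm2)(D-C)$, where $\dm2$ acts on the odd part of $P$.

The operator $U$ sends $t$ on $Y_1$ to $\pm t^{1/2}$ on $Y_1$. It sends $t$ on $Y_0$ to $t^2$ on $Y_0$ and $-t$ on $Y_1$. So $Z\equiv0\bmod2$, and on $Y_0$ even modulo $4$. The resulting function $G$ is constant on $Y_0$, say $0$. On $Y_1$ it therefore vanishes along the supersingular divisor $S$.

At $\dm2D'$ the local equation is \eqref{eq:ver}, so $G$ is not constant on $Y_1$. Its other poles are at cusps. Those coming from $Y_0$ have total order at most $b_0$. Those coming from $Y_1$ have total order at most $2b_1$ and involve only even powers of $t$. Hence
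\[
i(X_1(M))/12\le\deg S\le2d'+2b_1+b_0\le14 .
\]
This leaves only $M=17$, where $\deg S=12$.

\emph{The case $b_0=0$.} Let $D_2$ be the image of $D$ on $X_1(17)$ under $E\mapsto E/\dm{17P}$, which squares the coordinate $t$. Write $A_2D_2=\ddiv F$. Modulo $4$ the local equations are $(t+1)/(t-1)$ at $d'$ points and $1$ elsewhere. So $k=(F-1)/2$ has degree $d'$ modulo $2$. It takes values in $\F_2$ at the eight rational cusps. It also does so at the eight $\mu$-cusps, where $F(c)\in\Q(\sqrt{17})\subset\Q_2$ by Lemma \ref{lem:values}. This gives $16\le2d'$, which is false.

\emph{The case $b_0>0$.} Now $d'$ is $5$ or $6$. The elliptic curves in question have $34$ points over $\F_{32}$ or $68$ over $\F_{64}$. Since $h(-127)=5$ and $h(-247)=6$, there is one diamond orbit of closed points in each degree; let $D_5$ and $D_6$ represent them. For some rational cusps $c,c',c''$, not necessarily distinct,
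\begin{equation}\label{eq:34}
\ddiv G=S+c''-2D_6-c\quad\text{or}\quad \ddiv G=S+c''-2D_5-c-2c' .
\end{equation}
Give the rational cusps of $X_1(17)$ the following values in $\torz{73}\times\torz8$:
\[
\begin{array}{c|rrrrrrrr}
&c_1&c_2&c_3&c_4&c_5&c_6&c_7&c_8\\\hline
\bmod\,73&1&27&22&-1&-22&10&-10&-27\\
\bmod\,8&0&2&1&4&5&3&7&6
\end{array}
\]
Each $\ddiv\vartheta_a$ has value $(0,-1)$. As reduction is injective, the value of a divisor depends only on its class modulo $2$. The class $S$ of forms of weight one has value $(0,1)$.

Let $g$ be the sum of the weight one Eisenstein series attached to $aP$ for $a=1,2,3,5$. Modulo $2$ its expansion at $c_k$ is
\[
\sum_a\Bigl((ak\bmod17)+\sum_{0<\nu\equiv\pm ak\ (17)}\frac{t^\nu}{1-t^\nu}\Bigr).
\]
Let $H$ be the Hasse invariant. The zeros of $g$ at rational cusps are $2c_2+2c_5+c_6+c_7$, and those of $g+H$ are $c_1+2c_3+3c_4+c_8$. There are no other points of degree at most $3$. So the remaining zeros are irreducible, and we may take them as $D_6$ and $D_5$. Their values are $(-10,1)$ and $(-15,5)$.

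The first case of \eqref{eq:34} now requires $c-c''=(20,7)$, which has no solution. The second requires $c+2c'-c''=(30,7)$, whose only solution is $(c,c',c'')=(c_3,c_2,c_8)$. Then $b_0=b_1=1$, and comparing divisors gives
\[
G=\frac{H}{(g+H)^2}\cdot\frac{\vartheta_4^3\vartheta_5}{\vartheta_2\vartheta_3\vartheta_7^2\vartheta_8}.
\]
At $c_2$ this begins $t^{-2}+t^{-1}$. But the polar part at $c'$ involves only even powers of $t$.
\end{proof}

\begin{proposition}\label{prop:32}
The groups $\torz{32}$ and $\torz{40}$ do not occur over septic fields.
\end{proposition}

\begin{proof}
Let $Y_a$ be the component with $\#A^0=2^a$, and $d_a$ the degree of $D$ on it. There is one supersingular point $s$. The involution $\sigma=\dm{1+n/2}$ fixes $16$ cusps, none of them on $Y_0$. Off $Y_0$ we have $\frac n2P\in\mu_2$, so $\sigma$ is the identity modulo $2$ there. On $Y_1$ it is $t\mapsto-t$.

By (R3), $D$ can meet $s$ only if $n=32$. Suppose it does. Then $0<v(z(2P))<v(z(4P))<\frac14$. So $(x(2P)-x(P))/(x(4P)-x(P))$ has valuation strictly between $0$ and $\frac12$, and the local degree is at least $3$.

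We check that $(1-\sigma)D\equiv0\bmod2$ at $s$ as well. In the deformation ring, which is regular, $2=\epsilon\eta$ with $\epsilon=z(16P)$. Here $\eta$ cuts out $Y_0$, on which $z(P)$ is a parameter, and $\sigma$ is the identity modulo $\epsilon$. Let $f$ be a local equation of $D$. Its order on $Y_0$ is $24\sum(1-v(\epsilon))$, summed over the points of $D$ reducing to $s$. This is even, because $12v(\epsilon)$ is the valuation of $\Delta/(x(16P)-x(P))^6$, a rational function on $X$. Hence $\sigma f/f=1+\epsilon g$ with $g$ regular on $Y_0$. Dividing by $1+\epsilon\tilde g$, for a regular lift $\tilde g$ of $g|_{Y_0}$, gives the required local equation.

\emph{Case 1: the points on $Y_0$ reduce to cusps.} Their shadow $C$ is rational, and $(1-\sigma)(D-C)=\ddiv F$ with $0<\deg F\le7+d_0$. By Lemma \ref{lem:inv}, $F=\pm1$ at the $16$ fixed cusps. Changing the sign of $F$, we may assume that the reduction of $(F+1)/2$ on $Y_0$ does not vanish at $s$. By (R4), $F+1$ then has at most $7-d_0$ zeros off $Y_0$. So $16\le(7-d_0)+(7+d_0)$, which is false.

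\emph{Case 2: there is a point $D'$ on $Y_0$.} Then $d_0\ge d'\ge5$, and the rest of $D$ reduces to cusps on $Y_0,Y_1,Y_2$. The curve $Y_1$ is the Igusa curve of level $n/2$. It has genus one, and its rational points are $s$ and four cusps. With origin $s$ we have $Y_1(\F_2)=Y_1(\F_8)\simeq\torz5$. For $n=40$ it has one more cusp, of degree $4$. So $dt/t$ vanishes at $s$ to order $4$ for $n=32$, and to order $8$ for $n=40$.

The operator $U$ sends $t$ on $Y_0$ to $t^2$ above its Frobenius image, and to $t$ on $Y_1$. The second map identifies $Y_0/\sigma$ with $Y_1$. Points off $Y_0$ stay off $Y_0$. Hence $(1-\sigma)(U-1)D\equiv0\bmod2$ is the divisor of a function $F$, with $F\circ\sigma=1/F$.

Let $h$ and $k$ be the reductions of $(F-1)/2$ on $Y_0$ and $Y_1$, with the sign of $F$ chosen so that they vanish at $s$. As $h$ is $\sigma$-invariant, we regard both as functions on $Y_1$. By Lemma \ref{lem:inv}, $\deg k=d'$, since $Y_1$ has no point of degree $3$.

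By Lemmas \ref{lem:values} and \ref{lem:inv}, $F=\pm1$ at $24$ cusps, the fixed ones and the $\mu$-cusps. Off $Y_0$ it has $b\le21-2d_0$ poles, and $F+1$ has $b$ zeros by (R4). So $F-1$ has at least $24-b$ zeros there. Since $Y_0\to Y_1$ ramifies at $s$, (R4) gives
\[
\ord_sh\ge12-b\ge2d_0-9 .
\]
Next consider $F_2(x)=\prod_{y\in Ux}F(y)$. On $Y_0$, $(F_2-1)/2$ reduces to $h^2+k$. Since $U^tU-2$ is killed by $1-\sigma$, the divisor of $F_2$ is $(1-\sigma)(2-U^t)D$. It has at most $4(7-d_0)$ poles off $Y_0$. Moreover $F_2=1$ at all $24$ cusps $c$. Indeed, the two cusps of $Uc$ are either exchanged by $\sigma$, or are conjugate and among the $24$. Therefore
\[
\ord_s(h^2+k)\ge2d_0-2,\qquad\text{and so}\qquad \ord_sk\ge4d_0-18 .
\]
This excludes $d_0=7$. We finish by using the parities in Lemma \ref{lem:inv}.

If $d_0=6$, the zero divisor of $k$ is $6s$, and $k+1$ vanishes at every cusp. So $n=32$, and $6s$ is equivalent to the sum of the four cusps plus $2c$, for a cusp $c$. This gives $2c=0$, which is false.

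Let $d_0=5$ and $n=32$. Then $dk=d(h^2+k)$ vanishes at $s$ to order at least $8$, so $\ord_sk\ge4$ by \eqref{eq:k}. The zeros of $k$ are $4s+c$. Those of $k+1$ are the other three cusps plus $2c'$, with $c'\ne c$. This gives $c=-c+2c'$, which is false.

Let $d_0=5$ and $n=40$. The ten zeros of $k^2+k$ are $2s$ and the cusps. So $k+1$ vanishes at the quartic cusp and at one rational cusp $c$. The divisor of $dt/t$ shows that the quartic cusp has sum $0$. This gives $c=-c$, which is false.
\end{proof}

\section{The non-cyclic groups}\label{sec:noncyclic}

On $X_1(2,n)$ let $Y_1$ be the component with $A^0=\dm Q$. The involution $\tau\colon P\mapsto P+Q$ acts on it by $t\mapsto-t$. Suppose that $D'$ lies on $Y_1$, and that the points of $D$ off $Y_1$ reduce to cusps with $\#A^0\le4$ and have a rational shadow $C$. Then Proposition \ref{prop:key} gives
\begin{equation}\label{eq:tau}
(1-\tau)(D-C)=\ddiv F,\qquad\deg F\le7+\deg C .
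\end{equation}
We let $k$ be the non-constant function on $Y_1$ from Lemma \ref{lem:inv}, and put $\Psi=(F-1)/(F+1)$.

\begin{proposition}\label{prop:22}
The groups $(2,22)$, $(2,26)$ and $(2,30)$ do not occur over septic fields.
\end{proposition}

\begin{proof}
The three components are copies of $X_1(M)_{\F_2}$, $M=11,13,15$, and are permuted transitively by automorphisms of $X$. They have positive genus, $10,12,16$ cusps and $5,7,8$ supersingular points. By Lemma \ref{lem:cusp} and (R3) we may assume that \eqref{eq:tau} holds, with $d'\ge4$. The divisor is $\equiv0\bmod2$, so $\deg k=d'$. Hence $2d'$ is at least the number of cusps on $Y_1$.

If $d'=5$, then $M=11$, and the zeros of $k$ and $k+1$ are the two diamond orbits of cusps. So $k$ descends to a function of degree $1$ on $X_0(11)$, which is absurd.

If $d'\ge6$, then $(F-1)/2$ has at most one simple pole on each of the other components, so it is constant there. Thus $k^2+k$ also has double zeros at all supersingular points, and $2d'\ge20$.
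\end{proof}

\begin{proposition}\label{prop:28}
The groups $(2,28)$ and $(2,36)$ do not occur over septic fields.
\end{proposition}

\begin{proof}
There are components $Y_1,Y_2$ with $\#A^0=2$ and $Y_3,Y_4$ with $\#A^0=4$, and automorphisms of $X$ exchange each pair. Geometrically each is a double cover of $X_1(M)$, $M=7,9$, with $12$ or $16$ cusps. The supersingular points form one closed point $S$, of degree $2$ or $3$. By Lemma \ref{lem:cusp} and (R3), we may assume that $D'$ lies on $Y_1$ with $d'\ge5$, or that $M=7$ and six points of $D$ reduce to distinct non-cuspidal points of the component $Y_3$ with $A^0=\dm{7P}$. In the second case we use \eqref{eq:tau} with $Y_3$ and the involution $Q\mapsto Q+14P$ in place of $Y_1$ and $\tau$.

If $C$ has no cusp on $Y_3\cup Y_4$, the divisor is $\equiv0\bmod2$ and misses $Y_4$. So $k$ takes a value in $\F_2$ on $S$, and $14\ge2\deg k\ge12+4$, which is false.

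Otherwise $d'=5$ and $\deg F\le9$. As $2\deg k\ge12$, the function $k$ has a pole at $S$. By \eqref{eq:k} this pole is not simple, because $dt/t$ vanishes at $S$. So $\deg k=9$, and all zeros and poles of $\Psi$ are on $Y_1$. By (R4), $\Psi$ is then a $2$-adic unit at a rational cusp $c$ on $Y_2$. But $F(c)=1+2g$ with $g\in\Z_2$, and $\Psi(c)=g/(g+1)$ is never a unit.
\end{proof}

The last group is the most delicate one. It does occur in degree $6$ \cite{N6}.

\begin{proposition}\label{prop:24}
The group $(2,24)$ does not occur over septic fields.
\end{proposition}

\begin{proof}
Put $P'=3P$. The components $Y_1,\dots,Y_5$ have $A^0$ generated by $Q$, $Q+4P'$, $Q+2P'$, $P'$, $P'+Q$. Each has $8$ cusps. There is one supersingular point $s$, and all shadows are rational. Write $d_i$ for the degree of $D$ on $Y_i$, and $v_i,\deg_i$ for $v_{Y_i},\deg_{Y_i}$.

\emph{Step 1: a point reducing to $s$ has local degree at least $8$.} The curve has good reduction over a totally ramified extension $L$ of degree $1$ or $3$. Up to units $z(2R)=\prod_{T\in E[2]}z(R+T)$, and so, up to units,
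\[
z(2P')=z(P')^2z(P'+Q)^2,\qquad 2=z(Q)z(Q+4P')z(Q+2P')^2z(P')^4z(P'+Q)^4 .
\]
Hence $e_L\ge12$, and we may assume that the extension is cubic. Inertia acts on the leading terms of all $z(R)$ by the same character. So the orders of $z(P')$, $z(Q)$, $z(P'+Q)$ are congruent modulo $3$. If they are not all equal, one is at least $4$ and $e_L\ge24$. If they are equal, the residue field is not $\F_2$. Both cases give the claim.

\emph{Step 2: three identities.} On $X_1(2,8)$ a Legendre invariant is $r^4$, with $r=2y/(1-y^2)$ for a coordinate $y$. On $X$ the function $r$ has degree $16$. In a suitable numbering, its fibres over $0,\infty,\pm i,1,-1$ are the cusps on $Y_1,\dots,Y_5$. From the expansion $\lambda=16q^{1/2}+\cdots$ we get $v_1(r)=1$, $v_2(r)=-1$, and $v_i(r^4-1)=4$ for $i\ge3$. Apply (R4) with $r$, $(r-1)/(r+1)$ and $(r^2+1)/(r^2-1)$. For any function whose divisor avoids $s$, this gives
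\begin{equation}\label{eq:rec}
\begin{gathered}
\deg_1-\deg_2=16(v_1-v_2),\qquad \deg_4-\deg_5=16(v_4-v_5),\\
\deg_3-\deg_4-\deg_5=16v_3-8v_4-8v_5 .
\end{gathered}
\end{equation}

\emph{Step 3: $D$ has a non-cuspidal point on $Y_1\cup Y_2$.} Suppose not. If $D$ reduces to cusps and $d_4=d_5=0$, it is equivalent to its shadow, which contradicts the gonality. By (R3), the remaining possibilities are $d_4+d_5=4$, and $d_3=6$ with non-cuspidal reduction.

The involution $\sigma=\dm{13}$ is the identity modulo $2$ on $Y_3,Y_4,Y_5$, and is $t\mapsto-t$ on $Y_3$. Let $C$ be the shadow of the points on $Y_1\cup Y_2$, and write $(1-\sigma)(D-C)=\ddiv F$. Normalize $F$ as in Lemma \ref{lem:inv}. It stays rational, because an element of $\Q(i)$ that is $\equiv1\bmod2$ and has rational square is rational. Choose the sign so that $(F-1)/2$ vanishes at $s$.

By (R4), $F+1$ has $d_i$ zeros on $Y_i$ for $i\ge3$, and none at $s$. So $F-1$ vanishes at $8-d_3$ or more cusps on $Y_3$, and has at most $6-d_4-d_5$ further zeros. By Step 1, none of these reduces to $s$.

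The function $\Psi=(F-1)/(F+1)$ changes sign under $\sigma$. At a cusp on $Y_4$ or $Y_5$ with field $\Q(\zeta_8)$, the involution $\sigma$ acts as $\zeta_8\mapsto-\zeta_8$. So the coefficients of $\Psi$ there lie in $\zeta_8\Q(i)$. Hence $v_i(\Psi)\in\frac12\Z$ for all $i$, and $8\mid\deg_4\Psi-\deg_5\Psi$ by \eqref{eq:rec}.

Zeros on $Y_4$ and $Y_5$ come in fours. So this excludes $d_4+d_5=4$, and for $d_3=6$ it gives $\deg_4\Psi=\deg_5\Psi=0$. Then $8\mid\deg_3\Psi$ by \eqref{eq:rec}. But $(F-1)/2$ is non-constant on $Y_3$ and vanishes at $s$, so $-6\le\deg_3\Psi<0$.

\emph{Step 4: a relation on $X_1(24)$.} We may now assume that $D'$ lies on $Y_1$, with $d'\ge4$. Take $F,k,\Psi$ from \eqref{eq:tau}. Let $\phi\colon X\to X/\tau=X_1(24)$ be the quotient map, given by $E\mapsto E/\dm Q$. Write $c_j$ for the closed cusp of $X_1(24)$ at which $P$ is $q^{j/24}$ times a root of unity. The cusps on $Y_1$ form the ramification divisor $R$ of $\phi$, and we identify them with $c_1,c_5,c_7,c_{11},c_3,c_9$. The cusps on $Y_2$ lie above $c_2,c_{10},c_6$. We have $\ddiv r=R-\phi^*L$ with $L=3c_2+3c_{10}+c_6-c_1-c_5-c_7-c_{11}$.

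Since $\Psi$ changes sign under $\tau$, we can write
\[
\ddiv\Psi=R_+-R_-+\phi^*(M_+-M_-),\qquad R=R_++R_-,\qquad R_++M_+-M_-\sim L,
\]
where $R_\pm+\phi^*M_\pm$ are the divisors of zeros and poles. If $\deg M_\pm\le3$, then $M_\pm$ is cuspidal, by the classification in degrees at most $3$.

The Tate curve shows that the weight two form $x(aP)-x(bP)$ on $X_1(24)$ has divisor
\[
\sum_j\frac{\min(|aj|,|bj|)}{\gcd(j,24)}\,c_j ,
\]
where $|\cdot|$ is the distance to $24\Z$. These divisors are all equivalent, and $\ddiv\Delta$ is equivalent to six times any of them. Solving these relations leaves a group of order $480$ in degree zero, with the coordinates below. There are no further relations, since $J_1(24)(\Q)$ is generated by rational cuspidal divisors and has order $480$ \cite[Corollary 4.14 and Table 2]{DEHMZ}.
\[
\begin{array}{c|rrrrrr|rrr|rrr|r}
&c_1&c_5&c_7&c_{11}&c_3&c_9&c_2&c_{10}&c_6&c_4&c_{12}&c_0,c_8&L\\\hline
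\deg&1&1&1&1&2&2&1&1&2&2&2&4&4\\
\bmod\,5&1&-1&1&-1&1&-1&0&0&0&0&0&0&0\\
\bmod\,3&1&1&-1&-1&0&0&0&0&0&0&0&0&0\\
\bmod\,8&0&2&2&0&2&2&1&7&0&5&1&6&4\\
\bmod\,2&0&1&1&0&0&0&0&1&0&0&1&0&1\\
\bmod\,2&0&0&0&0&1&1&0&0&1&0&1&0&1
\end{array}
\]
We shall see that $M_\pm$ are cuspidal or equivalent to their shadows. Let $n_j$ be the order, which is odd, of $k/(k+1)$ at the cusp $c_j$ of $Y_1$. Put
\[
(\alpha,\beta,\gamma)=\tfrac12(n_1-n_{11},\ n_7-n_5,\ n_3-n_9),\qquad N=\sum|n_j|\deg c_j .
\]
The table then gives $\alpha+\beta+\gamma\equiv0\bmod5$ and $\alpha\equiv\beta\bmod3$. Diamond operators change the overall sign and exchange $\alpha$ and $\beta$. Up to these symmetries, the solutions allowing $N\le14$ are
\begin{equation}\label{eq:list}
(0,0,0),\quad(2,-1,-1),\quad(1,1,-2),\quad(2,2,1),\quad(4,1,0),
\end{equation}
and they require $N\ge8,10,12,12,14$ respectively.

\emph{Step 5: $k$ is regular at $s$.} We may assume $k(s)=0$. The order $\rho$ of this zero is even. By (R4), $\Psi$ has $d_1$ poles and $d_1-\rho$ zeros on $Y_1$, so $\deg R_\pm\ge8-d_1$. Since $8\le\deg F\le14-d_1$, we get $d_1\le6$ and $\deg M_\pm\le3$. So $\Psi$ is a modular unit and $N=2d_1-\rho\le10$.

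In the first case of \eqref{eq:list}, $\ddiv\Psi$ is $\sigma$-invariant. Then $F$, and hence $D$, is invariant under $\sigma$ or $\sigma\tau$, which is impossible.

In the second case $d_1=6$, $\rho=2$ and $\deg F=8$. Thus $R_+=c_1+c_5+c_9$ and $M_-=c_{11}+c$ with $c\in\{c_2,c_{10}\}$, while $M_+$ has degree $2$ and avoids $R$. The divisor $c_1+c_5+c_9-c_{11}$ has the same last five coordinates as $L$. So $M_+$ has the same last five coordinates as $c$. The table contains no such $M_+$.

\emph{Step 6: $k$ has a pole at $s$.} The order $\rho$ of the pole is at least $2$, by \eqref{eq:k}. Both functions $F\pm1$ have $\deg_1=\rho$ and $v_1=1\le v_2$, and by Step 1 their divisors avoid $s$. So $\deg_2\ge\rho$ by \eqref{eq:rec}. On the other hand $\deg_1+\deg_2\le2d_3\le4$. Hence $\rho=d_3=2$, and $(d_1,d_2)$ is $(5,0)$ or $(4,1)$. Moreover each of $F\pm1$ has $d_1+2$ zeros on $Y_1$, $2d_2+2$ zeros on $Y_2$, and no others.

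It follows that $M_\pm$ has degree at most $3$ on the image of $Y_1$, and degree $d_2+1\le2$ on the image of $Y_2$. By (R3) it reduces to cusps, so it is equivalent to its shadow.

We have $N=2d'+4$ and $\sum n_j\deg c_j=0$. The second equation makes $\alpha+\beta$ even. The case $(0,0,0)$ would make $D'$ invariant under $\sigma$, but $Y_1/\sigma$ has no ordinary non-cuspidal point of degree $2$. The case $(1,1,-2)$ forces $N=14$ and so $d_2=0$. Then $c_6$ does not occur in the shadows of $M_\pm$, and the last row of the table makes $\gamma$ odd, a contradiction.

So we are in the case $(2,2,1)$, and up to diamond operators
\[
(n_1,n_{11},n_7,n_5,n_3,n_9)=(3,-1,1,-3,1,-1).
\]
At most one point of $D$ is near a cusp of $Y_1$, so $\deg R_\pm\ge3$ and $\deg M_\pm\le3$. Thus $\Psi$ is a modular unit with six zeros on $Y_1$, which gives $(d_1,d_2)=(4,1)$.

The divisor of $\Psi$ avoids the cusp of $C$ on $Y_2$. So the part of $M_+-M_-$ below $Y_2$ is $\pm(c_6-2c)$ with $c\in\{c_2,c_{10}\}$. Now the last row of the table makes $\gamma$ even. This final contradiction completes the proof.
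\end{proof}

\section{The proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have excluded every group in Table \ref{tab:groups} as a subgroup of $E(K)$. So each member of $\Phi(7)$ is on the list. The groups in \eqref{eq:inf} occur. The points of degree $7$ on $X_1(25)$, $X_1(33)$ and $X_1(36)$ in \cite{vH} give torsion groups containing $\torz{25}$, $\torz{33}$ and $\torz{36}$. These three groups are maximal on the list, so they are the full torsion groups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:points}]
The conditions are necessary by Theorem \ref{thm:main}. The points exist by \cite[Theorem 3]{DvH}, \cite[\S4]{NV} and \cite{vH}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{abramovich} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996), 1005--1011.
\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025).
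\bibitem{CCRS} P. Clark, P. Corn, A. Rice and J. Stankewicz, \emph{Computation on elliptic curves with complex multiplication}, LMS J. Comput. Math. 17 (2014).
\bibitem{DEHMZ} M. Derickx, A. Etropolski, M. van Hoeij, J. Morrow and D. Zureick-Brown, \emph{Sporadic cubic torsion}, Algebra Number Theory 15 (2021).
\bibitem{DvH} M. Derickx and M. van Hoeij, \emph{Gonality of the modular curve $X_1(N)$}, J. Algebra 417 (2014).
\bibitem{DKSS} M. Derickx, S. Kamienny, W. Stein and M. Stoll, \emph{Torsion points on elliptic curves over number fields of small degree}, Algebra Number Theory 17 (2023).
\bibitem{DN} M. Derickx and F. Najman, \emph{Classification of torsion of elliptic curves over quartic fields}, arXiv:2412.16016.
\bibitem{DS} M. Derickx and A. Sutherland, \emph{Torsion subgroups of elliptic curves over quintic and sextic number fields}, Proc. Amer. Math. Soc. 145 (2017).
\bibitem{vH} M. van Hoeij, \emph{Low degree places on the modular curve $X_1(N)$}, arXiv:1202.4355.
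\bibitem{kamienny} S. Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. 109 (1992).
\bibitem{katz} N. Katz, \emph{Serre--Tate local moduli}, in Lecture Notes in Math. 868, Springer, 1981.
\bibitem{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.
\bibitem{KeM} M. Kenku and F. Momose, \emph{Torsion points on elliptic curves defined over quadratic fields}, Nagoya Math. J. 109 (1988).
\bibitem{KL} D. Kubert and S. Lang, \emph{Modular units}, Springer, 1981.
\bibitem{mazur} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).
\bibitem{merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).
\bibitem{N5} F. Najman, \emph{Classification of torsion of elliptic curves over quintic fields}, arXiv:2609.12846.
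\bibitem{N6} F. Najman, \emph{Classification of torsion of elliptic curves over sextic fields}, arXiv:2611.03933.
\bibitem{NV} F. Najman and M. Varivoda, \emph{Torsion groups of elliptic curves that appear infinitely often over septic, octic and nonic fields}, arXiv:2602.03513.
\bibitem{ogg} A. Ogg, \emph{Hyperelliptic modular curves}, Bull. Soc. Math. France 102 (1974).
\bibitem{RT} \emph{Rational torsion of modular Jacobians}, preprint, arXiv:2612.16634.
\bibitem{vatsal} V. Vatsal, \emph{Multiplicative subgroups of $J_0(N)$ and applications to elliptic curves}, J. Inst. Math. Jussieu 4 (2005).
\bibitem{wohlfahrt} K. Wohlfahrt, \emph{An extension of F. Klein's level concept}, Illinois J. Math. 8 (1964).
\end{thebibliography}

\end{document}
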